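\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BH}{\mathbf{H}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\ep}{\epsilon}

\title[Finite groups involved in subgroups of the Mapping Class Group]
{A subgroup of the Mapping Class Group is virtually abelian or involves all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a subgroup of the Mapping Class Group of a closed orientable surface. We prove that, unless $G$ is virtually abelian, every finite group is a quotient of a finite index subgroup of $G$. The main step is to show that the extension of a surface group by suitable powers of any independent pseudo-Anosov classes is virtually special.
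\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

We write $\Gamma_g$ for the group of orientation-preserving mapping classes of the closed orientable surface $\Sigma_g$ of genus $g$.

One says that a finite group $H$ is \emph{involved} in a group $G$ when some finite index subgroup of $G$ maps onto $H$. Answering a question of Hamenst\"adt, Masbaum and Reid \cite{MR1} proved that all finite groups are involved in $\Gamma_g$, and also in the Torelli group when $g\geq 2$. Our main result determines exactly which subgroups of $\Gamma_g$ have this property.

\begin{theorem}\label{main}
Let $g\geq 1$ and let $G$ be any subgroup of $\Gamma_g$. Then every finite group is involved in $G$ if and only if $G$ is not virtually abelian.
\end{theorem}

No finite generation or normality is assumed. One direction is immediate: if $G$ has a normal abelian subgroup of index $m$, then no non-abelian simple group of order greater than $m$ is involved in $G$. The case $g=1$ is also easy, because $\SL(2,\BZ)$ is virtually free. For $g\geq 2$, a subgroup that is not virtually abelian contains a non-abelian free group \cite{Iv,Mc}, but this alone does not suffice. For instance, $\Sp(2g,\BZ)$ contains such free groups and does not involve all finite groups (see \cite{LR1,MR1}).

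Earlier work on the question rests on linear representations. Masbaum and Reid, and independently Funar \cite{Fu}, applied Strong Approximation to quantum representations to obtain simple quotients of $\Gamma_g$ of unbounded rank, such as $\PSL(N,q)$. These quotients were applied to normal subgroups in \cite{MR2}. Detcherry, Godfard and Santharoubane \cite{DGS} have recently made the construction effective and extended it to surfaces with boundary. Grunewald, Larsen, Lubotzky and Malestein \cite{GLLM} gave another proof for $\Gamma_g$, using the homology of finite covers. To apply such methods to a subgroup, one needs its image to have large Zariski closure, and we know of no such statement for an arbitrary subgroup. A different question about finite quotients of general subgroups, Ivanov's Frattini conjecture, was recently settled by Detcherry and Kalfagianni \cite{DK}.

We deduce Theorem \ref{main} from a profinite form of the Tits alternative. By a \emph{principal congruence subgroup} we mean the kernel of $\Gamma_g\to\Out(\Pi/\Pi')$, where $\Pi'$ is a characteristic subgroup of finite index in $\Pi=\pi_1(\Sigma_g)$.

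\begin{theorem}\label{main2}
Let $g\geq 2$ and suppose that $G<\Gamma_g$ is not virtually abelian. Then $G$ contains a free group $\Phi$ of rank $2$ such that every finite index subgroup of $\Phi$ contains $\Phi\cap\Lambda$ for some principal congruence subgroup $\Lambda$. In particular, the closure of $G$ in the profinite completion of $\Gamma_g$ contains a free profinite group of rank $2$.
\end{theorem}

The finite quotients in Theorem \ref{main2} come from cube complexes. We call a group \emph{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex. Pseudo-Anosov classes are \emph{independent} if their pairs of fixed points in the space $\PML$ of projective measured laminations are pairwise disjoint.

\begin{theorem}\label{special}
Let $f_1,\dots,f_r$ be independent pseudo-Anosov classes on a closed orientable surface $S$ of genus at least $2$. There is $d\geq 1$ such that, for every sufficiently large multiple $n$ of $d$, the classes $f_1^n,\dots,f_r^n$ freely generate a free group whose preimage in $\Aut(\pi_1(S))$ is hyperbolic and virtually special.
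\end{theorem}

Freeness and hyperbolicity are due to Farb and Mosher \cite{FM}; what is new is virtual specialness. For $r=1$ this is a theorem of Agol and Wise \cite{Ag,Wi}. For $r\geq 2$ the closest earlier result is that of Mj \cite{Mj}, with an appendix by Manning, Mj and Sageev. He asks whether all hyperbolic surface-by-free groups are virtually special, and proves this for free groups preserving certain tight trees of homologous curves with large subsurface projections. Theorem \ref{special} requires nothing of the $f_i$ beyond independence.

Here is the plan of the proof of Theorem \ref{special}. We build walls out of horizontal subsurfaces joined along curves. Walls of this shape go back to Cooper, Long and Reid \cite{CLR}, and appear in the work of Masters \cite{Mas}, Dufour \cite{Du} and Mj \cite{Mj}. Our subsurfaces come from a ping-pong argument on the circle at infinity. Given a closed curve $c$ and a large $k$, it produces a finite cover of $S$ containing disjoint lifts of $c$ and $f_i^k(c)$. Seen from either curve, their complement extends only in directions close to an invariant lamination of $f_i$. Pieces belonging to different generators therefore diverge, and this makes the walls quasiconvex. We then show that finitely many orbits of walls cut every non-trivial element of $\pi_1(S)$, which is enough by a theorem of Groves and Manning.

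In \S\ref{sec2} we state the known results that we use. The walls are constructed in \S\ref{sec3}, and the three theorems are proved in \S\ref{sec4}. We close in \S\ref{sec5} with some consequences and remaining questions.

\section{Laminations, hyperbolic extensions and separability}\label{sec2}

\subsection{}\label{lam}
References for this subsection are \cite{CB} and \cite{Iv}. Fix a hyperbolic metric on $S$, so that $\pi=\pi_1(S)$ acts on the hyperbolic plane $\BH$. A \emph{line} is a complete geodesic in $\BH$, identified with its pair of ends in the circle $\partial\BH$. An \emph{axis} is the axis of a non-trivial element of $\pi$. Axes are dense in the space of lines, and distinct axes have no common end. The group $\Aut(\pi)$, which contains $\pi$, acts on $\partial\BH$ by homeomorphisms. It therefore acts on lines and half-planes, preserving crossing and inclusion, and it permutes the axes.

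Let $\lambda$ be a minimal filling geodesic lamination of $S$, lifted to $\BH$. The ends of its leaves are called the \emph{ends of $\lambda$}. No leaf is isolated, every half-leaf has dense image in $\lambda/\pi$, and the complementary regions are finite-sided ideal polygons. This has the following consequences.
\begin{itemize}
\item[(L1)] If a line shares an end with $\lambda$, then its $\pi$-translates accumulate on every leaf. No axis shares an end with $\lambda$. Distinct minimal filling laminations have no common end.
\item[(L2)] If a line crosses no leaf, then both its ends are ends of $\lambda$.
\item[(L3)] If $\xi\in\partial\BH$ is not an end of $\lambda$, then leaves cut off arbitrarily small neighbourhoods of $\xi$.
\end{itemize}
For (L3), note that a ray to $\xi$ crosses leaves at arbitrarily large times. If these did not shrink to $\xi$, a subsequence would converge to a leaf ending at $\xi$.

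Let $f_1,\dots,f_r$ be as in Theorem \ref{special} and put $D=\{f_1^{\pm1},\dots,f_r^{\pm1}\}$. For $s\in D$ let $\lambda_s$ be the attracting lamination of $s$. These are distinct minimal filling laminations. On $\PML$, the maps $s^k$ converge to $\lambda_s$ as $k\to\infty$, uniformly outside any neighbourhood of $\lambda_{s^{-1}}$.

Replacing the $f_i$ by their $d$-th powers for a suitable $d$, we assume (P1) and (P2) below until the end of \S\ref{pfspecial}.
\begin{itemize}
\item[(P1)] For all $n\geq1$, the group $F_n=\langle f_1^n,\dots,f_r^n\rangle$ is free on these generators, and its preimage $E_n<\Aut(\pi)$ is hyperbolic.
\end{itemize}
This is possible by \cite{FM}. Write $F=F_1$ and $E=E_1$, and let $p:E\to F$ be the projection, whose kernel is $\pi$.
\begin{itemize}
\item[(P2)] There are elements $\phi_s\in p^{-1}(s)$, with $\phi_{s^{-1}}=\phi_s^{-1}$, and leaves $m_s$ of $\lambda_s$, with the following properties. The leaf $m_s$ crosses $m_{s^{-1}}$ and shares no end with another leaf of $\lambda_s$. The element $\phi_s$ has exactly four fixed points on $\partial\BH$: the ends of $m_s$, which attract, and the ends of $m_{s^{-1}}$, which repel.
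\end{itemize}
To arrange this, take a power of $f_i$ fixing a non-singular point and the four half-leaves issuing from it, and lift it so as to fix a preimage of that point.

\subsection{}
Fix a word metric $d_E$ on $E$, write $(x|y)_z$ for the Gromov product, and fix $\delta\geq0$ such that
\[(x|y)_w\geq\min\{(x|z)_w,(z|y)_w\}-\delta\qquad(x,y,z,w\in E).\]
Fix also a metric inducing the topology of $\overline E=E\cup\partial E$, and a point $o\in\BH$ lying on no axis.

We need two facts about the way $\pi$ sits in $E$. The first is due to Mitra \cite{Mi1,Mi2}; see \cite{MjR} for the identification of his ending laminations with geodesic laminations on $S$.

\begin{theorem}\label{CT}
There is a continuous map $\kappa:\partial\BH\to\partial E$ such that $x_i\to\kappa(\xi)$ in $\overline E$ whenever $x_i\in\pi$ and $x_io\to\xi$. If $\kappa(\xi)=\kappa(\eta)$ and $\xi\neq\eta$, then there is a minimal filling lamination none of whose leaves crosses the line $\xi\eta$.
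\end{theorem}

The second is due to Dowdall, Kent and Leininger \cite[Theorem 1.3]{DKL}.

\begin{theorem}\label{DKL}
Every finitely generated subgroup of infinite index in $\pi$ is undistorted in $E$.
\end{theorem}

\subsection{}
Our criterion for virtual specialness uses the following notion.

\begin{definition}
An $E_n$-invariant set $\mathcal W$ of partitions of $E_n$ into two non-empty subsets is \emph{admissible} if it has finitely many orbits, the stabilizers of its members are quasiconvex in $E_n$, and any two elements of $E_n$ are separated by finitely many of its members. It \emph{cuts} $\gamma\in E_n$ if the number of members separating $\gamma^{-k}$ from $\gamma^k$ is unbounded as $k\to\infty$.
\end{definition}

A finite union of admissible sets is admissible.

\begin{lemma}\label{criterion}
If some admissible set cuts every non-trivial element of $\pi$, then $E_n$ is virtually special.
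\end{lemma}

\begin{proof}
By a theorem of Sageev, a hyperbolic group acts cocompactly on the CAT(0) cube complex dual to finitely many orbits of walls with quasiconvex stabilizers (\cite[Theorem 3.1]{Sa}, see also \cite{HW}). Groves and Manning \cite[Theorems A and D]{GM} prove two statements about a cocompact action of a hyperbolic group on a CAT(0) cube complex with quasiconvex hyperplane stabilizers. The cell stabilizers are quasiconvex; and if they are also virtually special, then so is the group.

An element that is cut has unbounded orbits in the dual complex. So each cell stabilizer meets $\pi$ trivially and embeds in $F_n$. Being quasiconvex, it is a finitely generated free group, and hence is virtually special.
\end{proof}

Finally we recall some separability results. A group is \emph{conjugacy separable} if any two non-conjugate elements remain non-conjugate in some finite quotient.

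\begin{theorem}\label{sep}
\textup{(1)} \cite{Sc} Given a finitely generated $Q<\pi$ and a compact subset of $\BH/Q$, there is a finite index subgroup $\pi'<\pi$ containing $Q$ such that this subset embeds in $\BH/\pi'$.

\textup{(2)} \cite{Sc,LR2} Every finitely generated subgroup of a closed surface group is a retract of a finite index subgroup.

\textup{(3)} \cite[Theorem 1.1]{MZ} Every finite index subgroup of a virtually special hyperbolic group is conjugacy separable. In particular this holds for surface groups, where it is due to Stebe \cite{St}.
\end{theorem}

\section{The walls}\label{sec3}

In \S\S\ref{Ks}--\ref{walls} we fix an axis $\ell$, and let $C=\langle c\rangle$ be its stabilizer in $\pi$. The stabilizer of $\ell$ in $E$ normalizes $C$, so it contains $C$ with finite index because $E$ is hyperbolic. As $F$ is torsion-free, this stabilizer is $C$. Thus the lines $x\ell$ with $x\in E$ correspond bijectively to the cosets $xC$. Since $\ell$ is arbitrary, we also see that no non-trivial element of $F$ preserves a closed curve.

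\subsection{}\label{Ks}
Put $\Omega=\partial\BH\setminus\partial\ell$. The group $C$ acts properly and cocompactly on $\Omega$, and we fix an invariant Riemannian metric there. A line $m$ \emph{separates $\xi$ from $\ell$} if $\xi$ lies in one component of $\partial\BH\setminus\partial m$ and $\partial\ell$ lies in the other. For $s\in D$ let
\[K_s=\{\xi\in\Omega:\text{no leaf of $\lambda_s$ separates $\xi$ from $\ell$}\},\qquad \overline K_s=K_s\cup\partial\ell,\]
and let $U_s^\ep\subset\Omega$ be the open $\ep$-neighbourhood of $K_s$. These sets are $C$-invariant, and $\overline K_s$ is compact. By (L1), each point of $\Omega\setminus K_s$ is separated from $\ell$ by infinitely many $\pi$-translates of $m_s$.

\begin{lemma}\label{saturated}
The set $K_s$ consists of ends of $\lambda_s$, and $\kappa^{-1}(\kappa(\overline K_s))=\overline K_s$. In particular, $\kappa(K_s)\cap\kappa(\overline K_t)=\emptyset$ for $s\neq t$.
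\end{lemma}

\begin{proof}
The first assertion follows from (L3). Let $\xi\in\overline K_s$ and suppose $\kappa(\eta)=\kappa(\xi)$ with $\eta\neq\xi$. Let $\lambda$ be the lamination given by Theorem \ref{CT}. By (L2), $\xi$ and $\eta$ are ends of $\lambda$. By (L1) they lie in $\Omega$, and $\lambda=\lambda_s$. If $\eta\notin K_s$, then some translate of $m_s$ not ending at $\xi$ separates $\eta$ from $\ell$. It does not separate $\xi$ from $\ell$, so it crosses $\xi\eta$, which is impossible. The last assertion follows because $K_s\cap\overline K_t=\emptyset$ by (L1).
\end{proof}

\subsection{}
The next proposition supplies the horizontal pieces of the walls.

\begin{proposition}\label{cover}
Let $s\in D$, $t=s^{-1}$ and $\ep>0$. For all sufficiently large $k$ there are $\psi\in p^{-1}(s^k)$ and a finite index subgroup $\pi'<\pi$ containing $c$ and $\psi c\psi^{-1}$ with the following properties.
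\begin{enumerate}
\item Distinct lines of $\mathcal L=\pi'\ell\cup\pi'\psi\ell$ are disjoint.
\item Let $R$ be a complementary region of $\mathcal L$ in $\BH$, and let $u\ell$ be a side of $R$. Then every other side of $R$ has both ends in $uU_s^\ep$ if $u\in\pi'$, and in $uU_t^\ep$ if $u\in\pi'\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each point of $\Omega\setminus K_s$ is interior to a compact arc in $\Omega$ whose endpoints are joined by a $\pi$-translate of $m_s$. By (P2), two such arcs are nested or disjoint. The set $\Omega\setminus U_s^\ep$ is compact modulo $C$, so finitely many $C$-orbits of these arcs cover it with their interiors. Keeping the maximal arcs, we obtain $I_1,\dots,I_a$ such that the arcs $c^eI_i$ are pairwise disjoint and their interiors cover $\Omega\setminus U_s^\ep$. We may assume $a\geq1$. Choose arcs $I'_{a+1},\dots,I'_q$ in the same way for $t$.

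By (L1) and (L2), infinitely many $C$-orbits of $\pi$-translates of $m_s$ cross $\ell$, and likewise for $m_t$. So we can choose $y_i,y_i'\in\pi$ for $1\leq i\leq q$ as follows.
\begin{itemize}
\item For $i\leq a$, the leaf $y_im_s$ joins the endpoints of $I_i$. The leaves $y_i'm_t$ with $i\leq a$ cross $\ell$ and lie in distinct $C$-orbits.
\item For $i>a$, the leaf $y_i'm_t$ joins the endpoints of $I_i'$. The leaves $y_im_s$ with $i>a$ cross $\ell$ and lie in distinct $C$-orbits.
\end{itemize}
Put $\psi_i=y_i\phi_s^k(y_i')^{-1}\in p^{-1}(s^k)$ and let $k\to\infty$.

Suppose $i\leq a$. Since $(y_i')^{-1}\ell$ crosses $m_t$, property (P2) gives $\psi_i\ell\to y_im_s$. It also shows that $\psi_i^{-1}$ converges to one end of $y_i'm_t$, locally uniformly on $\partial\BH\setminus I_i$. We regard this end as a degenerate arc and call it $I_i'$. Symmetrically, for $i>a$ we have $\psi_i^{-1}\ell\to y_i'm_t$, and $\psi_i$ converges locally uniformly on $\partial\BH\setminus I_i'$ to an end of $y_im_s$, which we call $I_i$.

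Distinct translates of $m_s$ neither cross nor share an end. Hence the sets $c^eI_i$, for $e\in\BZ$ and $1\leq i\leq q$, are pairwise disjoint. Choose compact arcs $A_i\subset\Omega$, independent of $k$, such that $I_i$ is interior to $A_i$ and the arcs $c^eA_i$ are still pairwise disjoint. Choose $A_i'$ around $I_i'$ in the same way. For large $k$ and every $i$ we have $A_i\cup\psi_iA_i'=\partial\BH$, that is,
\begin{equation}\label{pingpong}
\psi_i(\partial\BH\setminus A_i')\subset A_i,\qquad \psi_i^{-1}(\partial\BH\setminus A_i)\subset A_i'.
\end{equation}
For $i\leq a$, the set $I_i\setminus U_s^\ep$ is a compact subset of the interior of $I_i$. Similarly for $I_i'\setminus U_t^\ep$ with $i>a$. So for large $k$ we also have
\begin{equation}\label{guards}
\begin{aligned}
&\text{each point of $\Omega\setminus U_s^\ep$ is separated from $\ell$ by some $c^e\psi_i\ell$,}\\
&\text{each point of $\Omega\setminus U_t^\ep$ is separated from $\ell$ by some $c^e\psi_i^{-1}\ell$.}
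\end{aligned}
\end{equation}

Fix such a $k$. Consider a word
\[w=c^{e_0}\psi_{i_1}^{\sigma_1}c^{e_1}\cdots\psi_{i_l}^{\sigma_l}c^{e_l}\qquad(l\geq1)\]
in which the signs $\sigma_j=\pm1$ alternate and no subword $\psi_i^{\pm1}c^0\psi_i^{\mp1}$ occurs. By \eqref{pingpong} and induction on $l$, both ends of $w\ell$ lie in the arc $c^{e_0}A_{i_1}$ if $\sigma_1=1$, and in the arc $c^{e_0}A'_{i_1}$ if $\sigma_1=-1$. So $w\ell$ is disjoint from $\ell$.

Put $\psi=\psi_1$, and let $Q<\pi$ be generated by $c$, $\psi c\psi^{-1}$ and the elements $\psi_i\psi^{-1}$. If $u,u'\in Q\cup Q\psi$, then $u^{-1}u'$ lies in $C$ or is given by a word as above. Therefore $\ell$ and $\psi\ell$ project to disjoint simple closed geodesics in $\BH/Q$. By Theorem \ref{sep}(1), the same is true in $\BH/\pi'$ for some finite index subgroup $\pi'$ containing $Q$. This proves (1).

For (2) we may assume that $u=1$ or $u=\psi$. An end of another side of $R$ lies in $u\Omega$, and no line of $\mathcal L$ separates it from $u\ell$. Since $\mathcal L$ contains all the lines $c^e\psi_i\ell$ and $\psi c^e\psi_i^{-1}\ell$, the conclusion follows from \eqref{guards}.
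\end{proof}

\subsection{}
Say that $yC$ is \emph{$(s,\ep)$-ahead} of $xC$ if both ends of $y\ell$ lie in $xU_s^\ep$. An \emph{$\ep$-chain} is a sequence $C_0,\dots,C_k$ of left cosets of $C$ in $E$, with $k\geq1$, together with elements $s_i,t_i\in D$ such that
\begin{itemize}
\item $C_{i+1}$ is $(s_i,\ep)$-ahead of $C_i$ for $0\leq i<k$;
\item $C_{i-1}$ is $(t_i,\ep)$-ahead of $C_i$, and $t_i\neq s_i$, for $0<i<k$.
\end{itemize}
We call $s_0$ its \emph{initial direction}. These notions are invariant under left multiplication by $E$. Let $L(\ep)$ be the least distance in $E$ from $C$ to a coset that is $(s,\ep)$-ahead of $C$ for some $s$.

\begin{lemma}\label{chain}
\textup{(1)} $L(\ep)\to\infty$ as $\ep\to0$.

\textup{(2)} Let $\ep$ be sufficiently small. Given an $\ep$-chain $C_0,\dots,C_k$ and points $x_0\in C_0$, $x_k\in C_k$, there are points $x_i\in C_i$ for $0<i<k$ such that
\[kL(\ep)\leq\sum_{i=1}^k d_E(x_{i-1},x_i)\leq 2\,d_E(x_0,x_k).\]

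\textup{(3)} Let $N$ be a neighbourhood of $\kappa(\overline K_s)$ in $\overline E$. If $\ep$ is sufficiently small, then every $\ep$-chain with $C_0=C$ and initial direction $s$ has $C_k\subset N$.
\end{lemma}

\begin{proof}
Only finitely many $C$-orbits of cosets $yC$ come within a given distance of $C$. For each of them, the ends of the axis $y\ell$ miss $K_s$, by (L1) and Lemma \ref{saturated}. So they miss $U_s^\ep$ for small $\ep$. This proves (1).

The cosets $yC$ are quasigeodesics with uniform constants, and the limit set of $yC$ is $\kappa(y\,\partial\ell)$. By (1), the diameter in $\overline E$ of a coset that is $(s,\ep)$-ahead of $C$ therefore tends to $0$ uniformly with $\ep$. Any neighbourhood of $\overline K_s$ contains $U_s^\ep$ for small $\ep$. This proves (3) for $k=1$.

We claim that there is $B\geq0$ such that the following holds for all small $\ep$.
\begin{itemize}
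\item[$(*)$] Suppose that $C'$ is $(s,\ep)$-ahead and $C''$ is $(t,\ep)$-ahead of $C$, where $s\neq t$. Then there is $z\in C$ with $(x'|x'')_z\leq B$ for all $x'\in C'$ and $x''\in C''$.
\end{itemize}
Choose a compact set $K_s^0$ with $CK_s^0=K_s$. By Lemma \ref{saturated}, the sets $\kappa(K_s^0)$ and $\kappa(\overline K_t)$ have neighbourhoods $N'$ and $N''$ with disjoint closures in $\overline E$. The Gromov product at $1$ is bounded on $N'\times N''$. Choose $z\in C$ so that the line of $z^{-1}C'$ has an end within $\ep$ of $K_s^0$. For small $\ep$, the previous paragraph gives $z^{-1}C'\subset N'$ and $z^{-1}C''\subset N''$. This proves $(*)$.

Now assume also that $L(\ep)>4(B+\delta)$. Choose the points $x_i$, $0<i<k$, to minimize the sum in (2). Then $x_i$ minimizes $(x_{i-1}|x_{i+1})_z$ over $z\in C_i$, so $(x_{i-1}|x_{i+1})_{x_i}\leq B$ by $(*)$. We show by induction that
\begin{equation}\label{ind}
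(x_0|x_{i+1})_{x_i}\leq B+\delta\qquad(0\leq i<k).
\end{equation}
This is clear for $i=0$. If it holds for $i-1$, then
\[(x_{i-1}|x_0)_{x_i}=d_E(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>B+\delta.\]
Since $\min\{(x_{i-1}|x_0)_{x_i},(x_0|x_{i+1})_{x_i}\}\leq (x_{i-1}|x_{i+1})_{x_i}+\delta$, it holds for $i$.

From \eqref{ind} we get $d_E(x_0,x_{i+1})\geq d_E(x_0,x_i)+\frac12d_E(x_i,x_{i+1})$, and (2) follows. The same induction from the other end gives $(x_0|x_k)_{x_1}\leq B+\delta$, so that $(x_1|x_k)_{x_0}\geq L(\ep)-B-\delta$. Taking $x_0=1$, we see that every point of $C_k$ is close to $C_1$ in $\overline E$, uniformly as $\ep\to0$. Thus (3) follows from the case $k=1$.
\end{proof}

\subsection{}\label{walls}
Let $0<j<n$. The elements of $F_n\cup F_nf_1^j\cup\dots\cup F_nf_r^j$ will be called \emph{$j$-stations}, or just stations. They are the vertices of a tree, a subdivision of the Cayley tree of $F_n$. Its edges are the pairs $(v,vf_i^j)$ and $(vf_i^j,vf_i^n)$ with $v\in F_n$, and we call them \emph{segments}. The segments at a station $v$ are indexed by the set $D_v$ of directions in which they leave it. Thus $D_v=D$ for $v\in F_n$, and $D_v=\{f_i^{\pm1}\}$ for $v\in F_nf_i^j$. A \emph{line at $v$} is a line $x\ell$ with $p(x)=v$. The lines at $v$ form one $\pi$-orbit.

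Fix $\ep$ so small that Lemma \ref{chain}(2) holds and $L(\ep)>0$. Suppose that $j$ and $n-j$ are so large that Proposition \ref{cover} applies to all the pairs $(s,k)=(f_i,j)$ and $(f_i,n-j)$. For each pair fix the resulting $\psi$, $\pi'$ and $\mathcal L$.

Let $e=(v,vs^k)$ be a segment. There are finitely many families of lines $x\mathcal L$ with $p(x)=v$, one for each coset $x\pi'$. Their complementary regions are the \emph{tiles over $e$}. Because $\pi'$ contains $c$ and $\psi c\psi^{-1}$, each line at $v$ or at $vs^k$ belongs to exactly one of these families. So it borders exactly one tile over $e$ on each side. Each family is the preimage of a multicurve in a finite cover of $S$. Hence the stabilizer $Q_R<\pi$ of a tile $R$ is finitely generated, has infinite index in $\pi$, and has finitely many orbits on the sides of $R$.

Define a bipartite graph $\mathcal Y$. Its vertices are the tiles, and the half-planes bounded by lines at stations. A half-plane is joined to a tile if it contains the tile and its boundary line is a side of the tile. Thus a half-plane at $v$ has exactly one neighbour over each segment at $v$. The group $E_n$ acts on $\mathcal Y$ with finitely many orbits of vertices. A \emph{wall} is a connected component $T$ of $\mathcal Y$, and the \emph{lines of $T$} are the boundaries of its half-planes.

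Consider a non-trivial path without backtracking between two half-planes of $T$. By Proposition \ref{cover}(2), the cosets of its successive lines form an $\ep$-chain. If the path starts at the station $v$, the initial direction lies in $D_v$. By Lemma \ref{chain}(2), the first and last cosets are different. So distinct half-planes of $T$ have distinct boundary lines.

\begin{lemma}\label{qc}
The stabilizer $W<E_n$ of a wall $T$ is quasiconvex in $E_n$.
\end{lemma}

\begin{proof}
Let $|T|\subset E$ be the union of the cosets corresponding to the lines of $T$. For a tile $R$ of $T$, define $|R|$ similarly using its sides. The group $W$ has finitely many orbits on the vertices of $T$, and contains their stabilizers in $E_n$. So $|T|$ is a finite union of $W$-orbits, and $|R|$ is a finite union of $Q_R$-orbits.

By Theorem \ref{DKL}, each $Q_R$ is undistorted in $E$. Hence there is a constant $A$, independent of $R$, such that any $x,y\in|R|$ are joined within $|R|$ by at most $A\,d_E(x,y)$ steps of length at most $A$. By Lemma \ref{chain}(2), any $x,y\in|T|$ are joined within $|T|$ by at most $2A\,d_E(x,y)$ such steps. So $W$ is finitely generated and undistorted in $E$. It is therefore undistorted, and so quasiconvex, in the hyperbolic group $E_n$.
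\end{proof}

We next associate a partition to a wall. Let $X$ be a tile, or a half-plane bounded by an axis. Say that $x\in E$ \emph{lies in} $X$ if $o\in x^{-1}X$. Here $x^{-1}$ acts on a tile through the half-planes whose intersection it is. An axis \emph{separates} $x,y\in E$ if they lie in different half-planes bounded by it.

Only finitely many lines at a given station separate $x$ from $y$. Indeed, all but finitely many of these lines bound a half-plane whose arc at infinity is so short that its images under $x^{-1}$ and $y^{-1}$ both miss $o$. Also, $x$ lies in only finitely many tiles over a given segment.

Fix a wall $T$ and count modulo $2$. Let $\omega_v(x,y)$ be the number of lines of $T$ at $v$ that separate $x$ from $y$. Let $\tau_e(x)$ be the number of tiles of $T$ over $e$ in which $x$ lies. An element not lying in a tile lies beyond exactly one of its sides. So the number of sides separating $x$ from $y$ is odd precisely when exactly one of $x,y$ lies in the tile. Summing over the tiles of $T$ over $e=(v,v')$ counts each line of $T$ at $v$ or $v'$ once, and gives
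\[\tau_e(x)+\tau_e(y)=\omega_v(x,y)+\omega_{v'}(x,y).\]
As the stations and segments form a tree, it follows that there are functions $\chi_v:E\to\BZ/2\BZ$, unique up to adding a common constant, with
\[\chi_v(x)+\chi_v(y)=\omega_v(x,y),\qquad \chi_v+\chi_{v'}=\tau_e.\]
When $p(x)$ is a station, put $\chi_T(x)=\chi_{p(x)}(x)$. Then
\begin{equation}\label{chi}
\chi_T(x)+\chi_T(y)=\omega_{p(x)}(x,y)+\sum_e\tau_e(y),
\end{equation}
where $e$ runs over the segments between $p(x)$ and $p(y)$. We say that $T$ \emph{separates} $x$ from $y$ if $\chi_T(x)\neq\chi_T(y)$. By \eqref{chi} and the previous paragraph, only finitely many walls do so.

Each $\chi_T$ partitions $E_n=p^{-1}(F_n)$, and the construction is $E_n$-equivariant. Let $\mathcal W(\ell,\ep,j)$ be the set of non-trivial partitions obtained. Each of them separates the ends of some edge in a fixed Cayley graph of $E_n$. So it arises from a uniformly bounded number of walls, and its stabilizer contains that of such a wall with finite index. By Lemma \ref{qc}, \emph{the set $\mathcal W(\ell,\ep,j)$ is admissible}.

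\subsection{}
We now let $\ell$ vary, and identify some elements that are cut.

\begin{proposition}\label{cut}
Let $t_0\in D'\subset D$. Let $\mathcal Z$ be a compact set of lines, each of which crosses $m_{t_0}$ and shares no end with $\lambda_t$ for $t\in D'\setminus\{t_0\}$. Then there is an integer $k(\mathcal Z)\geq1$ with the following property. If $j,n-j\geq k(\mathcal Z)$, then some admissible set cuts every $\gamma\in\pi\setminus\{1\}$ whose axis belongs to $x\mathcal Z$ for an element $x\in E$ such that $p(x)$ is a $j$-station and $D_{p(x)}=D'$.
\end{proposition}

\begin{proof}
A line $\nu\in\mathcal Z$ crosses three distinct $\pi$-translates of $m_{t_0}$, by (L1). Choose an axis $\ell$ so close to the middle one that the outer two separate the two ends of $\nu$ from $\ell$. Then $\nu$ crosses $\ell$ and has no end in the set $\overline K_{t_0}$ defined by $\ell$. By Lemma \ref{saturated}, it has no end in $\overline K_t$ for any $t\in D'$. These are open conditions on $\nu$. Since $\mathcal Z$ is compact and we may take finite unions of admissible sets, we can assume that they hold for all $\nu\in\mathcal Z$ with a single $\ell$.

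Let $d_0$ be the greatest distance from $o$ to a line of $\mathcal Z$. We claim that the following holds for small $\ep$.
\begin{itemize}
\item[$(**)$] If $y\in\pi$ and there is an $\ep$-chain from $C$ to $yC$ with initial direction in $D'$, then $y\ell$ is at distance more than $d_0$ from every line of $\mathcal Z$.
\end{itemize}
Suppose not, and take counterexamples $y_i$ with $\ep_i\to0$ and a common initial direction $t$. Changing $y_i$ within its coset, we can assume that $y_io$ stays a bounded distance from lines of $\mathcal Z$. By Lemma \ref{chain}(1) and (2), $d_E(1,y_i)\to\infty$. So, along a subsequence, $y_io$ tends to an end $\xi$ of a line of $\mathcal Z$, and $y_i\to\kappa(\xi)$. Lemma \ref{chain}(3) gives $\kappa(\xi)\in\kappa(\overline K_t)$. Then $\xi\in\overline K_t$ by Lemma \ref{saturated}, a contradiction.

Fix $\ep$ small enough for $(**)$ and for \S\ref{walls}. Choose $k(\mathcal Z)$ so that $\mathcal W(\ell,\ep,j)$ is defined whenever $j,n-j\geq k(\mathcal Z)$.

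Let $\gamma$ and $x$ be as in the statement, so that $\gamma_0=x^{-1}\gamma x\in\pi$ has its axis $\nu$ in $\mathcal Z$. Let $T$ be a wall having $x\ell$ as a line. Any other line of $T$ at $p(x)$ has the form $xy\ell$ with $y$ as in $(**)$. It separates $\gamma^ax$ from $\gamma^bx$ exactly when $y\ell$ separates $\gamma_0^ao$ from $\gamma_0^bo$. This never happens, because these points lie in the closed $d_0$-neighbourhood of $\nu$, which is convex. On the other hand, the sequence $(\gamma_0^ao)_{a\in\BZ}$ passes from one side of $\ell$ to the other exactly once. By \eqref{chi}, the sequence $\chi_T(\gamma^ax)$ changes value exactly once.

It follows that the walls $\gamma^iT$ are distinct, and that $2k$ of them separate $\gamma^{-k}x$ from $\gamma^kx$. The number of walls separating $\gamma^a$ from $\gamma^ax$ is finite and independent of $a$. Hence $\mathcal W(\ell,\ep,j)$ cuts $\gamma$.
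\end{proof}

\section{Proof of the main results}\label{sec4}

\subsection{Proof of Theorem \ref{special}}\label{pfspecial}

For $s\in D$, choose small open arcs about the two ends of $m_s$, and let $O_s$ be the set of lines joining them. Its closure $\overline O_s$ is compact and consists of lines crossing $m_{s^{-1}}$. By (P2), the sets $\phi_s^kO_s$ with $k\in\BZ$ decrease with $k$ and form a neighbourhood basis of $m_s$. Their union is the set of all lines crossing $m_{s^{-1}}$. We write $\iota$ for the geometric intersection number.

\begin{lemma}\label{intersect}
If the sets $O_s$ are small enough, there are $\theta>0$ and neighbourhoods $P_t$ of $\lambda_t$ in $\PML$ with the following property. Let $s\neq t$, let $\gamma$ be a closed geodesic with a lift in $O_s$, and let $\beta$ be a simple closed geodesic whose class lies in $P_t$. Then $\iota(\gamma,\beta)\geq\theta\operatorname{length}(\beta)$.
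\end{lemma}

\begin{proof}
By (L1) and (L2), $m_s$ crosses a leaf of $\lambda_t$. Take an open neighbourhood $O_{s,t}$ of that leaf, and make it and $O_s$ so small that each line of $O_s$ crosses each line of $O_{s,t}$ inside a fixed ball. Regard measured laminations as measures on the space of lines. The mass of $O_{s,t}$ divided by length is a lower semicontinuous function on $\PML$, and is positive at $\lambda_t$. So for $\beta$ near $\lambda_t$, the number of lifts of $\beta$ in $O_{s,t}$ is at least a fixed positive multiple of its length. All these lifts cross a segment of bounded length in the given lift of $\gamma$. Such a segment winds around $\gamma$ a bounded number of times, since $S$ has positive injectivity radius.
\end{proof}

Fix such sets $O_s$ and a simple closed curve $\beta$. Shrink the sets $P_t$ so that they are pairwise disjoint and do not contain $\beta$. For a line $\nu$ define its \emph{height in the direction $s$} by
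\[h_s(\nu)=\sup\{k\in\BZ:\nu\in\pi\phi_s^kO_s\}\in\BZ\cup\{\pm\infty\}.\]
The sets $\{h_s\leq k\}$ are closed, and $h_s(x^{-1}\nu)=h_s(\nu)-k$ when $p(x)=s^k$. If $\nu$ shares an end with $\lambda_s$, then $h_s(\nu)=\infty$ by (L1). If $\nu$ is an axis, then $h_s(\nu)$ is an integer. Indeed, $\pi\nu$ is then a closed set that does not contain $m_s$, and by (L1) and (L2) it contains a line crossing $m_{s^{-1}}$.

We apply Proposition \ref{cut} twice for each $s\in D$, both times with $t_0=s^{-1}$. First take $D'=\{s,s^{-1}\}$ and
\[\mathcal Z_s=\{\nu\in\overline O_s:h_s(\nu)\leq0\},\]
and put $k_0=\max_sk(\mathcal Z_s)$. Then take $D'=D$ and
\[\mathcal Z_s'=\{\nu\in\phi_s^{-k_0}\overline O_s:h_t(\nu)\leq k_0\text{ for all }t\neq s^{-1}\},\]
and put $k_1=\max_sk(\mathcal Z'_s)$. Let $n\geq2\max\{k_0,k_1\}$ be any integer so large that
\begin{equation}\label{ns}
t^k(\PML\setminus P_{t^{-1}})\subset P_t\qquad(t\in D,\ k\geq n).
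\end{equation}
Let $\mathcal W$ be the union of the admissible sets provided for the $\mathcal Z_s$ with all $j$ in the range $k_0\leq j\leq n-k_0$, and of those provided for the $\mathcal Z_s'$ with $j=k_1$. By Lemma \ref{criterion}, it is enough to show that $\mathcal W$ cuts every non-trivial $\gamma\in\pi$.

Suppose that $\gamma$, with axis $\nu$, is not cut. For $v\in F$ put $h_s(v)=h_s(x^{-1}\nu)$, where $x$ is any element of $p^{-1}(v)$. This is an integer, and $h_s(vs^k)=h_s(v)-k$. We make two observations, valid for all $v\in F_n$ and $s\in D$.

\smallskip
\noindent(a) \emph{There is $q\in\BZ$ with $|h_s(vs^{qn})|<k_0$.} Otherwise $v'=vs^{h_s(v)}$ is a $j$-station for some $j$ with $k_0\leq j\leq n-k_0$, and $D_{v'}=\{s,s^{-1}\}$. As $h_s(v')=0$, we have $x^{-1}\nu\in\mathcal Z_s$ for some $x\in p^{-1}(v')$. Then $\gamma$ is cut.

\smallskip
\noindent(b) \emph{If $|h_s(v)|<k_0$, then $h_t(v)>k_0$ for some $t\neq s^{\pm1}$.} Otherwise $x^{-1}\nu\in\mathcal Z_s'$ for some $x\in p^{-1}(v)$, and again $\gamma$ is cut.

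\smallskip
By (a) there are $v_1\in F_n$ and $s_1\in D$ with $|h_{s_1}(v_1)|<k_0$. Applying (b) and (a) alternately, we obtain infinite sequences satisfying
\[s_{i+1}\neq s_i^{\pm1},\qquad h_{s_{i+1}}(v_i)>k_0,\qquad v_{i+1}=v_is_{i+1}^{q_{i+1}n},\qquad |h_{s_{i+1}}(v_{i+1})|<k_0.\]
Necessarily $q_{i+1}\geq1$, so the elements $v_i$ are distinct. For $i\geq2$ consider the curves
\[\beta_i=v_i^{-1}v_1\beta=s_i^{-q_in}\cdots s_2^{-q_2n}\beta.\]
They are distinct, since $F$ acts freely on curves, and so their lengths tend to infinity. By \eqref{ns} and induction, $\beta_i\in P_{s_i^{-1}}$. The closed geodesic $v_i^{-1}\gamma$ has a lift in $O_{s_{i+1}}$, and $s_{i+1}\neq s_i^{-1}$. Lemma \ref{intersect} now gives
\[\iota(\gamma,v_1\beta)=\iota(v_i^{-1}\gamma,\beta_i)\geq\theta\operatorname{length}(\beta_i)\longrightarrow\infty.\]
The left side does not depend on $i$. This contradiction proves Theorem \ref{special}.\qed

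\subsection{Proof of Theorems \ref{main} and \ref{main2}}

Since $G$ may be reducible, we need to pass from a subsurface to the whole surface. Recall that $\Pi=\pi_1(\Sigma_g)$.

\begin{lemma}\label{subsurface}
Let $Y\subset\Sigma_g$ be a connected essential subsurface with fundamental group $\Pi_Y<\Pi$. Let $c\in\Pi_Y$ be non-trivial and non-peripheral, and let $N_Y$ be a finite index normal subgroup of $\Pi_Y$. There is a finite index characteristic subgroup $\Pi'<\Pi$ such that any $c'\in\Pi_Y$ that is conjugate to $c$ in $\Pi/\Pi'$ is conjugate to $c$ in $\Pi_Y/N_Y$.
\end{lemma}

\begin{proof}
The axis of $c$ lies in the interior of the convex hull of the limit set of $\Pi_Y$, and distinct translates of this hull have disjoint interiors. So if $x\in\Pi$ and $xcx^{-1}\in\Pi_Y$, then $x\in\Pi_Y$.

By Theorem \ref{sep}(2), there is a retraction $\rho:\Pi_1\to\Pi_Y$ with $\Pi_1$ of finite index in $\Pi$. Let $\Pi_1x_i$ be the cosets of $\Pi_1$ other than $\Pi_1$ itself, and put $c_i=x_icx_i^{-1}$. If $c_i\in\Pi_1$, then by the first paragraph it is not conjugate in $\Pi_1$ to $\rho(c_i)$. By Theorem \ref{sep}(3), these finitely many pairs remain non-conjugate in some finite quotient $\Pi_1/N_1$. Choose $\Pi'$ inside $N_1\cap\rho^{-1}(N_1\cap N_Y)$.

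Suppose $c'\equiv xcx^{-1}$ modulo $\Pi'$. Then $xcx^{-1}\in\Pi_1$, and applying $\rho$ gives
\[c'\equiv\rho(xcx^{-1})\pmod{N_1\cap N_Y}.\]
Thus $xcx^{-1}\equiv\rho(xcx^{-1})$ modulo $N_1$. By the choice of $N_1$, the element $x$ lies in none of the cosets $\Pi_1x_i$. So $x\in\Pi_1$, and $c'\equiv\rho(x)c\rho(x)^{-1}$ modulo $N_Y$.
\end{proof}

The next argument controls centralizers in finite quotients by means of conjugacy separability, as in Minasyan's work \cite{Min}. The use of centralizers for congruence questions appears in \cite{As}.

\begin{proof}[Proof of Theorem \ref{main2}]
Since $G$ is not virtually abelian, there is a connected essential subsurface $Y$, possibly all of $\Sigma_g$, and there are $a_1,a_2\in G$ which preserve $Y$ and restrict to independent pseudo-Anosov classes of its interior \cite{Iv,Mc}. Using a base point in $Y$, represent $a_1,a_2$ by automorphisms $\alpha_1,\alpha_2$ of $\Pi$ preserving $\Pi_Y$.

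Let $\Delta$ be the quotient of $\Pi_Y$ by the normal closure of the cubes of the boundary loops. As $Y$ is not a disc, an annulus or a pair of pants, $\Delta$ is the fundamental group of a closed hyperbolic $2$-orbifold whose cone points have order $3$. Choose a torsion-free characteristic subgroup $\pi=\pi_1(S)$ of finite index in $\Delta$.

The $\alpha_i$ induce automorphisms of $\Delta$ and of $\pi$. On $\pi$ they represent lifts $f_i$ of $a_i|_Y$ to the closed surface $S$. A $k$-pronged point of an invariant foliation at a puncture lifts to $3k$-pronged points, so the $f_i$ are pseudo-Anosov. Any two of the four invariant foliations on the interior of $Y$ can be realized transversely, and then so can their lifts. Hence $f_1$ and $f_2$ are independent.

Take $n$ as in Theorem \ref{special}. Let $\Phi$ be an abstract free group of rank $2$, whose generators act on $\Pi$, $\Delta$ and $\pi$ by $\alpha_1^n$ and $\alpha_2^n$. Then $\pi\rtimes\Phi$ is hyperbolic and virtually special. The same holds for $M=\Delta\rtimes\Phi$, which contains it with finite index. Choose $c\in\Pi_Y$ whose image $\bar c\in\Delta$ has infinite order; in particular $c$ is non-peripheral. The centralizer of $\bar c$ in $M$ contains $\langle\bar c\rangle$ with finite index, and so it lies in $\Delta$.

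Let $\Phi'<\Phi$ have finite index and put $M'=\Delta\rtimes\Phi'$. Let $M'u_i$ be the cosets of $M'$ in $M$ other than $M'$ itself. By what was just said, no $u_i\bar cu_i^{-1}$ is conjugate to $\bar c$ in $M'$. By Theorem \ref{sep}(3), this remains true in some finite quotient $M'/N$. Let $N_Y<\Pi_Y$ be the preimage of $N\cap\Delta$. Then, for $w\in\Phi$,
\begin{equation}\label{detect}
w(c)\text{ is conjugate to $c$ in }\Pi_Y/N_Y\quad\Longrightarrow\quad w\in\Phi'.
\end{equation}

Let $\Pi'$ be given by Lemma \ref{subsurface}, and let $\Lambda$ be the corresponding principal congruence subgroup. If the image of $w\in\Phi$ in $G$ lies in $\Lambda$, then $w(c)$ is conjugate to $c$ in $\Pi/\Pi'$. By the lemma and \eqref{detect}, $w\in\Phi'$. Since $\Phi'$ was arbitrary and $\Phi$ is residually finite, the map $\Phi\to G$ is injective, and its image has the required property. It follows that the profinite completion of $\Phi$ embeds in that of $\Gamma_g$.
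\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the remarks in \S\ref{sec1}, we may assume that $g\geq2$ and that $G$ is not virtually abelian. What remains is the argument used for subgroup separable groups in \cite{LR1}. Let $\Phi<G$ be as in Theorem \ref{main2}, and let $H$ be a finite group. There is an epimorphism $\sigma:\Phi_1\to H$ from a finite index subgroup $\Phi_1<\Phi$. Choose a principal congruence subgroup $\Lambda$ with $\Phi\cap\Lambda<\ker\sigma$. Then $\sigma$ extends to a homomorphism on $\Phi_1\Lambda$ that is trivial on $\Lambda$. The subgroup $G\cap\Phi_1\Lambda$ has finite index in $G$ and contains $\Phi_1$, so it maps onto $H$.
\end{proof}

\section{Comments}\label{sec5}

\noindent{\bf 1.}~For $g\geq2$, the proof shows that the epimorphism onto $H$ is the restriction of a homomorphism defined on a finite index subgroup of $\Gamma_g$ and trivial on a principal congruence subgroup. Theorem \ref{main} also applies to subgroups of any group that embeds in some $\Gamma_g$, such as a braid group.

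\medskip
\noindent{\bf 2.}~Theorem \ref{main} can be read as a rigidity statement. Let $\Gamma$ be any group in which some finite group is not involved. Then every homomorphism $\Gamma\to\Gamma_g$ has virtually abelian image. If in addition all finite index subgroups of $\Gamma$ have finite abelianization, then the image is finite. The only hypothesis needed for the first conclusion concerns the finite quotients of $\Gamma$.

\medskip
\noindent{\bf 3.}~Our arguments do not decide whether $\Gamma_g$ is large for $g\geq3$, and they give no bound on the index of the subgroup mapping onto $H$. They also use the freedom to pass to powers in an essential way. So they do not answer the question in \cite{Mj} for every hyperbolic surface-by-free group.

\medskip
\noindent{\bf 4.}~It is natural to ask whether Theorem \ref{main} holds for subgroups of the outer automorphism group of a free group. Proposition \ref{cover} depends on the circle at infinity, and we do not know a substitute for it in that setting.

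\end{document}
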